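\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\numberwithin{equation}{section}

\def\er{\mathbb R}
\def\rn{\mathbb R^n}
\def\zet{\mathbb Z}
\def\T{\mathcal T}
\def\K{\mathcal K}
\def\W{\mathcal W}
\def\epsilon{\varepsilon}
\def\id{\operatorname{id}}
\def\loc{\operatorname{loc}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\osc{\operatorname{osc}}
\def\sh{\operatorname{sh}}
\def\tr{\operatorname{tr}}
\def\step#1#2{\par\medskip\noindent{\bf Step~#1. #2.}\ }

\begin{document}

\title[Approximation of Sobolev homeomorphisms]{Piecewise affine approximation of Sobolev homeomorphisms in higher dimensions}
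\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq5$ and let $p\in(1,n-2)$ be a non-integer. Given any homeomorphism $f\in W^{1,p}(\Omega,\rn)$ of a bounded convex domain, we construct piecewise affine homeomorphisms converging to $f$ weakly in $W^{1,p}$. The convergence is strong if $f$ is almost everywhere differentiable with non-zero Jacobian. We also prove that an $L$-Lipschitz embedding of a cube in codimension at least three is a uniform limit of $C(n)L$-Lipschitz piecewise affine embeddings.
\end{abstract}

\maketitle

\section{Introduction}

The Ball--Evans problem asks whether a homeomorphism of class $W^{1,p}$ can be approximated in $W^{1,p}$ by piecewise affine homeomorphisms, or by diffeomorphisms \cite{Ball}. It comes from nonlinear elasticity, where admissible deformations are injective, while mollification and interpolation both destroy injectivity. The history of the problem is described in \cite{Hencl}.

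In this paper we address the piecewise affine form of \cite[Open Problem 1]{Hencl} in every dimension $n\geq5$, for exponents below $n-2$. By a homeomorphism of $\Omega$ we mean a homeomorphism onto its image. We write $R_f$ for the set of points at which $f$ is differentiable, in the classical sense, and $\det Df\neq0$. Our main result is the following.

\begin{thmx}\label{A}
Let $n\geq5$ and let $p\in(1,n-2)$ be a non-integer. Let $\Omega\subset\rn$ be open with $H^3(\Omega;\zet/2)=0$. Let $f\in W^{1,p}_{\loc}(\Omega,\rn)$ be a homeomorphism or, more generally, a uniform limit of homeomorphisms. Then for every compact $K\subset\Omega$ and every $\epsilon>0$ there is a locally finite piecewise affine homeomorphism $g:\Omega\to\rn$ with $\|g-f\|_{L^\infty(\Omega)}<\epsilon$ and
\begin{equation}\label{main}
\int_K|Dg-Df|^p\leq C\int_{K\setminus R_f}|Df|^p+\epsilon .
\end{equation}
The constant $C$ depends only on $n$ and $p$.
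\end{thmx}

\begin{corx}\label{B}
Let $n\geq5$, let $\Omega\subset\rn$ be a bounded convex domain and let $f:\Omega\to\rn$ be a homeomorphism.
\begin{enumerate}[\upshape(i)]
\item Let $f\in W^{1,p}(\Omega,\rn)$ with $p\in(1,n-2)$ a non-integer. Then there are finitely piecewise affine homeomorphisms $g_j$ with $\|Dg_j\|_{L^p}\leq C(n,p)\|Df\|_{L^p}$ which converge to $f$ locally uniformly and weakly in $W^{1,p}(\Omega,\rn)$.
\item If, in addition, $f$ is differentiable with $\det Df\neq0$ almost everywhere, then the convergence is strong.
\item If $f\in W^{1,s}(\Omega,\rn)$ for some $s>n-1$ and $\det Df\neq0$ almost everywhere, then $f$ is a strong $W^{1,p}$ limit of finitely piecewise affine homeomorphisms for every $1\leq p<n-2$.
\end{enumerate}
\end{corx}

Let us recall what is known. In the plane the problem was solved by Iwaniec, Kovalev and Onninen \cite{IKO} for $p>1$ and by Hencl and Pratelli \cite{HP} for $p=1$. In dimension three it was recently solved, for all $1\leq p<\infty$, in the preprints \cite{OA1,OA2}. A map which is already piecewise affine can be approximated by diffeomorphisms in dimensions three and four, by a theorem of Campbell, D'Onofrio and V\'itek \cite{CDV}, and by $\mathcal C^1$ homeomorphisms in every dimension, by a theorem of Campbell and Soudsk\'y \cite{CS}. By the latter result the map $g$ in Theorem~\ref{A} may instead be taken to be a $\mathcal C^1$ homeomorphism.

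For general Sobolev homeomorphisms in dimensions $n\geq4$, the results that we know from the literature are negative. Hencl and Vejnar \cite{HV} and Campbell, Hencl and Tengvall \cite{CHT} constructed homeomorphisms of the cube in $W^{1,p}$, $p<[n/2]$, whose Jacobian changes sign. Such maps are not strong limits of piecewise affine homeomorphisms. Hence the integral on the right of \eqref{main} cannot be omitted, and weak convergence in Corollary~\ref{B}(i) cannot be improved in general.

By Siebenmann's theorem \cite{Sieb}, a proper cell-like map between open subsets of $\rn$, $n\geq5$, is a uniform limit of homeomorphisms. So Theorem~\ref{A} also applies to cell-like Sobolev maps. In this form it is a higher-dimensional relative of the planar theorem of Iwaniec and Onninen \cite{IO} on monotone maps.

A map in $W^{1,p}$ is controlled on generic skeleta of dimension $k=[p]$. If $k<n/2$, a small perturbation embeds such a skeleton, and quantitative embedding results are available in that range, see for instance \cite{Guth,Min}. If $k\geq n/2$, self-intersections are stable. Topology still provides a piecewise affine embedding near $f$, but gives no bound on its derivative. We obtain such a bound whenever $k\leq n-3$. The simplest consequence is a quantitative form of the approximation theorem of \v Cernavski\u\i\ \cite{Cer} and Miller \cite{Mil}.

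\begin{thmx}\label{C}
Let $1\leq k\leq n-3$ and $k<p\leq\infty$. Every continuous injective map $f\in W^{1,p}([0,1]^k,\rn)$ is a uniform limit of piecewise affine embeddings $g_j$ with $\|Dg_j\|_{L^p}\leq C(n,p)\|Df\|_{L^p}$.
\end{thmx}

The idea is as follows. We cut the target by a grid of hyperplanes, which we call walls. We move the embedded skeleton so that the walls divide each of its simplices into a bounded number of standard pieces, however many sheets pass through the same place. Then we widen the walls and contract the boxes between them almost to points. All the uncontrolled complexity ends up inside the contracted boxes.

The argument with shadows in Lemma~\ref{wall} is a variant of Zeeman's sunny collapsing \cite{Zee}. Its closest qualitative relatives are the critical level embeddings of Kearton and Lickorish \cite{KL} and the slicing techniques of Edwards \cite{Ed} and Melikhov \cite{Mel}. What is new is that the number of pieces is bounded in terms of $n$ alone. Generic skeleta and homogeneous extension are familiar from manifold-valued Sobolev maps \cite{Bet}, and the use of finitely many local models follows Tukia and V\"ais\"al\"a \cite{TV}. The general plan, a purely topological replacement followed by reparametrizations which produce the estimate, also appears in dimension three in \cite{OA1}.

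Section~\ref{Prelim} collects the tools we need. Section~\ref{Constr} contains the construction and the proofs of the theorems. In Section~\ref{Rem} we explain the restrictions on $p$ and say what is not proved here.

\section{Preliminaries}\label{Prelim}

We abbreviate ``locally finite piecewise affine'' to PL, and we use the elementary theory of subdivisions, collapses and regular neighbourhoods from \cite{RS}. Simplices are closed, $\tau^\circ$ is the open simplex of $\tau$, and a set of negative dimension is empty. A map \emph{preserves} a set if it maps the set onto itself.

A PL homeomorphism between the boundaries of two PL balls extends to the balls by coning. Therefore a PL homeomorphism of a subcomplex which preserves all its cells extends to a PL homeomorphism of the whole complex which preserves all cells. A map is \emph{$C$-Lipschitz on each simplex} of a complex if this holds when each simplex is given the metric of a regular simplex with unit edges.

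By $Q(x,r)$ we denote the closed cube with centre $x$ and side $2r$, and by $\lambda Q$ the cube concentric with $Q$ and $\lambda$ times as large. The letters $c,C$ denote positive constants depending only on $n$ and $p$.

We use three results from geometric topology.

\begin{thm}[{\cite[Theorem 5.1]{EK}}]\label{EK}
Let $Q\subset\rn$ be a cube and $0<\lambda<1$. For every $\epsilon>0$ there is $\epsilon'>0$ with the following property. If $\varphi:Q\to\rn$ is an embedding with $|\varphi-\id|<\epsilon'$, then there is an embedding $\varphi'$ with the same image such that $|\varphi'-\id|<\epsilon$, $\varphi'=\id$ on $\lambda Q$ and $\varphi'=\varphi$ near $\partial Q$.
\end{thm}

\begin{thm}[{\cite[Essays I and IV]{KS}}]\label{KS}
Let $n\geq5$ and let $\Omega\subset\rn$ be open with $H^3(\Omega;\zet/2)=0$. Let $E\subset\Omega$ be a finite, possibly empty, union of disjoint closed cubes. Every homeomorphism $\Omega\to\rn$ which is PL near $E$ is a uniform limit of PL homeomorphisms that agree with it on $E$.
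\end{thm}

This is the classification theorem for PL structures together with the theorem that concordance implies isotopy. The only obstruction lies in $H^3(\Omega,E;\zet/2)$, which vanishes here.

\begin{thm}[\cite{Cer,Mil}]\label{CM}
If $k\leq n-3$, every topological embedding $[0,1]^k\to\rn$ is a uniform limit of PL embeddings.
\end{thm}

In the next three lemmas we fix a cubical grid of side $\delta$. We write $X$ for its $k$-skeleton, and $\K$ for a finite union of its closed cubes.

\begin{lemma}\label{Whitney}
Let $\rho:\K\to(0,\delta]$ be $1$-Lipschitz for the maximum norm. There is a triangulation $\T$ of $\K$, subdividing the faces of the grid, such that:
\begin{enumerate}[\upshape(i)]
\item $c\rho(x)\leq\diam\tau<\rho(x)$ whenever $x\in\tau\in\T$ and $\dim\tau>0$;
\item the vertices of such a simplex $\tau$ lie in a dyadic refinement of the grid with side comparable to $\diam\tau$, so that only boundedly many shapes occur;
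\item the vertices can be given $n+1$ colours so that the vertices of each simplex have different colours.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the maximal dyadic subcubes $Q$ with side at most $(10n)^{-1}\min_Q\rho$. Cubes which touch have comparable sides. Those faces of these cubes that contain no smaller face of the same dimension form a cell complex. Triangulate its cells in order of increasing dimension by coning from their centres, and colour each centre by the dimension of its cell.
\end{proof}

For a continuous map $f$ and a closed set $Y$ put
\begin{equation}\label{rho}
\rho_Y(x)=\sup\big\{r\leq\delta/4:\ \osc_{Y\cap Q(x,r)}f\leq\delta\big\}.
\end{equation}
This function is positive and $1$-Lipschitz for the maximum norm.

\begin{lemma}\label{Morrey}
Let $k<p<\infty$, let $\sigma$ be a cube of the grid, and let $f$ be continuous and of class $W^{1,p}$ on each $k$-plane of $X$ in $3\sigma$. Then
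$$
\int_{X\cap\sigma}(\delta/\rho_X)^p\,d\mathcal H^k\leq C\int_{X\cap3\sigma}(1+|Df|^p)\,d\mathcal H^k .
$$
\end{lemma}
\begin{proof}
Fix $q\in(k,p)$. For $x\in X\cap\sigma$ let $m(x)^q$ be the supremum over $r\leq\delta/4$ of $r^{-k}\int_{X\cap Q(x,r)}|Df|^q$. For such $r$ the set $X\cap Q(x,r)$ is a union of boundedly many $k$-cubes of side $2r$ with a common point. By Morrey's inequality the oscillation of $f$ on it is at most $Crm(x)$. Hence $\delta/\rho_X\leq4+Cm$. Now apply the maximal theorem in $L^{p/q}$ on the doubling space $X$.
\end{proof}

\begin{lemma}\label{Conc}
Let $k<p<k+1$. Let $\Omega$ contain all grid cubes which meet $\K$, let $F:\Omega\to\rn$ be PL, let $D_1\subset\K$ be a union of grid cubes and let $\epsilon>0$. There is a PL homeomorphism $\Gamma$ of $\Omega$, equal to the identity on $X\cup D_1$ and outside the cubes which meet $\K$, and preserving these cubes, such that for every grid cube $\sigma\subset\K$
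$$
\int_\sigma|D(F\circ\Gamma)|^p\leq C\delta^{n-k}\int_{X\cap\sigma}|DF|^p\,d\mathcal H^k+C\delta^nL_\sigma^p+\epsilon .
$$
Here derivatives on $X$ are tangential, and $L_\sigma$ is the largest Lipschitz constant of $F$ on a face of $\sigma$ contained in $D_1$, or zero if there is no such face.
\end{lemma}
\begin{proof}
We define $\Gamma$ on the faces in $\K$ in order of increasing dimension. Let $\sigma$ be a face of dimension $d>k$, not contained in $D_1$, with centre $0$, and suppose that $\Gamma$ is defined on $\partial\sigma$. Put
$$
\Gamma(sx)=\gamma(s)\Gamma(x),\qquad x\in\partial\sigma,\ 0\leq s\leq1,
$$
where $\gamma(0)=0$, $\gamma(s_0)=1-s_1$, $\gamma(1)=1$ and $\gamma$ is linear in between.

The energy of $F\circ\Gamma$ on $s_0\sigma$ is $O(s_0^{d-p})$, uniformly in $s_1$. As $s_1\to0$, the radial derivative of $F\circ\Gamma$ on $\sigma\setminus s_0\sigma$ tends to zero. Since $F$ is PL, the remaining derivatives converge boundedly and almost everywhere to those of the $0$-homogeneous extension of $F\circ\Gamma|_{\partial\sigma}$. As $p<d$, a choice of small $s_0$ and then of small $s_1$ gives
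$$
\int_\sigma|D(F\circ\Gamma)|^p\leq C\delta\int_{\partial\sigma}|D(F\circ\Gamma)|^p+\epsilon',
$$
with $\epsilon'>0$ as small as we wish.

The map $\Gamma$ is smooth and non-degenerate on each simplex of a triangulation of $\sigma$. We replace it by a secant approximation \cite[Theorems 8.8 and 9.6]{Munk}. This is a PL homeomorphism of $\sigma$ with the same boundary values, which is $\mathcal C^1$-close to $\Gamma$ on each simplex. The energy of $F\circ\Gamma$ changes arbitrarily little, because $DF$ is bounded and almost everywhere locally constant. Iterating the last inequality proves the estimate. We extend $\Gamma$ to the neighbouring cubes by coning.
\end{proof}

\section{The construction in codimension three}\label{Constr}

Put $a=10n$. Until the end of the proof of Proposition~\ref{Key}, \emph{the grid} is the cubical grid with vertex set $a\zet^n$. We are given a finite simplicial complex $T$, a subcomplex $B$, a PL embedding $h:|T|\to\rn$ and a finite union $P$ of closed grid cubes. We assume:
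\begin{enumerate}[(H1)]
\item $\diam h(\tau)<1$ for all $\tau\in T$;
\item $h^{-1}(P)=|B|$, the map $h$ is affine on the simplices of $B$, and it takes $B$ onto a subdivision of the complex of grid faces in $\partial P$;
\item every $\tau\in T\setminus B$ has dimension at most $n-3$, and $h(\tau\cap|B|)$ contains no segment parallel to a coordinate axis.
\end{enumerate}
The sets $P$ and $B$ may be empty. They are needed only for strong convergence, where $P$ is the region in which the approximation is already good.

\begin{prop}\label{Key}
There are a PL homeomorphism $\Theta$ of $\rn$ and a PL homeomorphism $G$ of $|T|$ such that:
\begin{enumerate}[\upshape(i)]
\item $|\Theta-\id|\leq C(n)$, and $\Theta$ preserves $P$ and every grid face in $\partial P$;
\item $G$ preserves every simplex of $T$;
\item $\Theta\circ h\circ G$ is $C(n)$-Lipschitz on each simplex of $T$.
\end{enumerate}
\end{prop}

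A \emph{wall of direction $i$} is a hyperplane $\{y_i=t\}$ with $\dist(t,a/2+a\zet)<1$. We shall choose one wall of each direction near each point of $a/2+a\zet$. Let $\W_i$ be the family of chosen walls of directions at most $i$. The \emph{strata} of $\W_i$ are the sets $\beta\setminus P$, where $\beta$ is a relatively open face of the arrangement $\W_i$.

A wall $W$ is \emph{clean} for a family of polyhedra if it has a PL bicollar $W\times[-1,1]$ which meets each member $E$ of the family in $(E\cap W)\times[-1,1]$. Cleanness is invariant under PL homeomorphisms of $\rn$, and the bicollar can be taken arbitrarily thin.

For $i=0,1,\dots,n$ we construct the walls $\W_i$, a subdivision $T_i$ of $T$ with at most $C$ simplices in each simplex of $T$, and an embedding $h_i=\Theta_i\circ h\circ G_i$. Here $\Theta_i$ is a PL homeomorphism of $\rn$ which is the identity on $P$ and satisfies $|\Theta_i-\id|\leq C$. The PL homeomorphism $G_i$ preserves the simplices of $T$ and is the identity on $|B|$. We require:
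\begin{enumerate}[(S1)]
\item $h_i$ maps each open simplex of $T_i$ into one open face of $\W_i$; if the simplex is not in $|B|$ and the face has dimension $m$, then the simplex has dimension at most $m-3$;
\item the coordinates of $h_i$ with index greater than $i$ oscillate by less than $1$ on each simplex of $T$;
\item each wall of direction $j\leq i$ is clean for the family consisting of $P$, the walls of $\W_{j-1}$ and the sets $h_i(\tau)$, $\tau\in T$.
\end{enumerate}
For $i=0$ we take $T_0=T$ and $h_0=h$.

The next two lemmas lead from $i-1$ to $i$. In them we write $h$ for $h_{i-1}$, and ``stratum'' means a stratum of $\W_{i-1}$. We call the $i$-th direction \emph{vertical}, and write $u$ for the $i$-th coordinate and $\pi$ for the projection which forgets it. The \emph{height} of $x\in|T|$ is $u(h(x))$. Let $S$ be the barycentric subdivision of $T_{i-1}$. A simplex of $S$ is \emph{free} if it is not contained in $|B|$. The stratum of a free simplex $\tau$ is the one containing $h(\tau^\circ)$. For a free simplex $\gamma$ put
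$$
D_\gamma=\big\{x\in|T|:\ \pi h(x)=\pi h(y)\text{ for some }y\in\gamma^\circ,\ y\neq x\big\}.
$$

\begin{lemma}\label{GP}
After composing $h$ with an arbitrarily small PL homeomorphism of $\rn$, which is the identity on $P$ and preserves the walls of $\W_{i-1}$, the following holds. The map $\pi h$ is finite-to-one on every free simplex. If $\tau,\gamma$ are free simplices with the same stratum, of dimension $m$, then
\begin{equation}\label{gp}
\dim(\tau^\circ\cap D_\gamma)\leq\dim\tau+\dim\gamma-(m-1).
\end{equation}
\end{lemma}
\begin{proof}
Triangulate $\rn$ so that $P$, the walls of $\W_{i-1}$ and all sets $h(\tau)$, $\tau\in S$, are subcomplexes, and subdivide barycentrically. Move the vertices in $h(|T|)\setminus P$ slightly and generically, each inside its stratum, and extend affinely. This gives a homeomorphism of the required kind.

Let $\alpha$ be a simplex of this triangulation which lies in $h(|T|)$ but not in $P$. Order its vertices by the dimension of the simplices whose barycentres they are. The vertices in $P$ come first, and by (H3) the projection $\pi$ is injective on their span. Each later vertex $v$ moves in a stratum of some dimension $m$, and by (S1) its predecessors span at most $m-4$ dimensions. A generic $v$ therefore avoids the vertical flat through its predecessors. So $\pi$ is injective on the perturbed $\alpha$.

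Now subdivide barycentrically once more and perturb the vertices again in the same way. If the perturbation is small, $\pi$ stays injective on the image of each $\alpha$ as above. Take two distinct points $x,y$ in open simplices $\alpha_1,\alpha_2$ of the new triangulation, both lying in $h(|T|)$ and in the same stratum $\beta$, of dimension $m$.

Suppose first that $x$ and $y$ have the same barycentric coordinates at all vertices in $\beta$. The last vertices of $\alpha_1$ and $\alpha_2$ lie in $\beta$, so they coincide. Then $x$ and $y$ lie in one old simplex $\alpha$, and their projections are different.

On the set of all other pairs, $\pi(x)-\pi(y)$ is a submersion onto an $(m-1)$-dimensional space, as a function of the positions of the vertices. By Sard's theorem, for generic positions its zero set has dimension at most $\dim\alpha_1+\dim\alpha_2-(m-1)$. This proves \eqref{gp}.
\end{proof}

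Such a perturbation keeps (S1)--(S3), and we assume from now on that it has been made.

\begin{lemma}\label{wall}
Let $\dist(t,a/2+a\zet)<1/2$, and suppose that no vertex of $S$ in $|B|$ has height $t$. Put $J=\{|u-t|\leq n+2\}$. There are
\begin{itemize}
\item a number $t'\in(t,t+1/2)$;
\item a function $w$ on $|T|$, affine on the simplices of $S$ and non-zero at the vertices;
\item a PL homeomorphism $\Theta$ of $\rn$, preserving vertical lines and equal to the identity on $P$ and outside $J$;
\item a PL homeomorphism $G$, preserving the simplices of $S$ and equal to the identity on $|B|$ and outside $h^{-1}(J)$,
\end{itemize}
such that $u\circ\Theta\circ h\circ G-t'$ and $w$ have the same sign at every point. The wall $\{u=t'\}$ is clean for the family consisting of $P$, the walls of $\W_{i-1}$ and the sets $\Theta h(\tau)$, $\tau\in S$.
\end{lemma}

\begin{proof}
The slab $J$ contains no horizontal hyperplane of the grid. So a vertical segment crossing $J$ lies either in $\partial P$, or in the interior of $P$, or in a single stratum.

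\step{1}{Lower and upper vertices}
The vertices of $S$ are the barycentres $b_\sigma$, $\sigma\in T_{i-1}$. We call $\dim\sigma$ the \emph{index} of $b_\sigma$. The vertex $b_\sigma$ is \emph{lower} if
$$
u(h(b_\sigma))+\dim\sigma<t\ \text{ and }\ \sigma\not\subset|B|,\qquad\text{or}\qquad u(h(b_\sigma))<t\ \text{ and }\ \sigma\subset|B|.
$$
Otherwise it is \emph{upper}. Let $K^-$ and $K^+$ be the unions of the simplices having only lower and only upper vertices, respectively. The other simplices are \emph{mixed}. By (S2) all heights in a mixed simplex lie in $(t-n-1,t+1)$. Points mapped under $J$ belong to $K^-$, and points mapped over $J$ belong to $K^+$.

The last vertex of a free simplex $\tau\subset K^-$ has index at least $\dim\tau$. Hence
\begin{equation}\label{low}
u\circ h<t+1-\dim\tau\quad\text{on }\tau .
\end{equation}
If a free simplex $\gamma\subset K^+$ has a stratum of dimension $m$, then by (S1) its first vertex has index at most $m-3-\dim\gamma$. Hence
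\begin{equation}\label{up}
u\circ h>t+2-m+\dim\gamma\quad\text{on }\gamma .
\end{equation}
Let $B^-$ be the set of points of $|B|$ with height at most $t$. It contains $K^-\cap|B|$ and misses $K^+$.

\step{2}{Shadows and trails}
We say that $x$ is \emph{below} $y$ if $h(x)$ and $h(y)$ lie in $J$, on one vertical line, and $x$ has the smaller height. For a compact polyhedron $L\subset|T|$ let $\sh L$ consist of $L$ and all points below a point of $L$. This is again a compact polyhedron. We call $L$ \emph{saturated} if $\sh L=L$. Every set $\sh L$ is saturated, and so is $B^-$.

Let $x$ lie in an open mixed simplex $\tau^\circ$, and let $v$ be the upper vertex of $\tau$ with the least index. Move $x$ along the ray from $v$, away from $v$, until it reaches the opposite face. Repeat this until $K^-$ is reached. The resulting broken line is the \emph{trail} of $x$. The trail of a point of $K^-$ is the point itself. For a compact polyhedron $M$ which misses $K^+$, let $\tr M$ be the union of the trails of its points.

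The set $\tr M$ is obtained in finitely many rounds, one for each index. Each round adds the radial segments which join a compact polyhedron, of dimension at most $\dim M$, to its projection from a vertex outside it. So $\tr M$ is a compact polyhedron which misses $K^+$, and
$$
\dim\tr M\leq\dim M+1 .
$$
A trail stays in the closed simplex in which it starts. The vertex of greatest index is removed last, if at all. Therefore a trail which starts outside $|B|$ can meet $|B|$ only in $K^-$.

We call $L$ \emph{descending} if $\tr L=L$. Every set $\tr M$ is descending. So is $B^-$, because $h$ is affine on the simplices of $B$ and their upper vertices have height greater than $t$.

If $L\supset K^-$ is descending and $\tau$ is mixed, then $L\cap\tau$ is collapsible. Indeed, it is a union of segments which point away from the first upper vertex and end on the opposite face, so it collapses along them onto its intersection with that face. Repeating this, we arrive at the simplex $K^-\cap\tau$.

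\step{3}{A set which is both saturated and descending}
We shall repeatedly replace $h$ by $h\circ g$, where $g$ is a PL homeomorphism which preserves the simplices of $S$ and is the identity on $K^-\cup K^+\cup|B|$. This does not change the sets $h(\tau^\circ)$, so \eqref{gp}, \eqref{low} and \eqref{up} remain true. We claim that after such replacements there is a saturated compact polyhedron $L$ with
\begin{equation}\label{L}
K^-\subset L,\qquad L\cap K^+=\emptyset,\qquad L\cap|B|=B^-,\qquad \tr L=L .
\end{equation}

Let $\alpha$ be an open simplex of some subdivision of $S$, lying outside $|B|$, and let $m$ be the dimension of its stratum. We call $\alpha$ \emph{good} if
\begin{align}
&u\circ h<t+1-\dim\alpha\quad\text{on }\alpha,\label{g1}\\
&\dim(\alpha\cap D_\gamma)\leq\dim\alpha+\dim\gamma-(m-1)\label{g2}
\end{align}
for all free $\gamma$ with the same stratum.

Suppose that $L$ satisfies \eqref{L} and is the union of a saturated set and of good simplices $\alpha_1,\dots,\alpha_l$ of dimension at most $d$. By \eqref{gp} and \eqref{low} this is true for $L=B^-\cup K^-$ with $d=n-3$. We show how to replace $d$ by $d-1$.

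First, $\sh L$ misses $K^+$. Otherwise a point of some $\gamma^\circ\subset K^+$ is below a point of some $\alpha_j$. Then $\gamma$ is free and has the same stratum as $\alpha_j$, and \eqref{g2} gives $\dim\alpha_j+\dim\gamma\geq m-1$. On the other hand, \eqref{up} and \eqref{g1} give
$$
t+2-m+\dim\gamma<t+1-\dim\alpha_j ,
$$
which is the opposite strict inequality.

Let $M_j$ be the closure of the set of points below $\alpha_j$. We have $\dim\gamma\leq m-3$ in \eqref{g2}, and $\pi h$ is finite-to-one on free simplices. Therefore
$$
\dim M_j\leq\dim\alpha_j-2,\qquad u\circ h\leq t+1-\dim\alpha_j\quad\text{on }M_j .
$$
Put $M=\sh L=L\cup\bigcup_jM_j$ and $L'=\tr M=L\cup\bigcup_j\tr M_j$. We have $M\cap|B|=B^-$, so by Step~2 the set $L'$ satisfies \eqref{L}.

Subdivide $S$ so that $M$ and all $\tr M_j$ are subcomplexes, and then subdivide barycentrically. For each simplex in $L'$ but not in $M$, move its barycentre slightly and generically inside the open simplex of $S$ containing it. Extending affinely, we get a homeomorphism $g$ of the allowed kind which is the identity on $M$.

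Let $\alpha\subset L'\setminus M$ be an open simplex of the last subdivision, contained in $\tau^\circ$ with $\tau\in S$. The last vertex of $\alpha$ has been moved generically in $\tau^\circ$, so
$$
\dim(g(\alpha)\cap D_\gamma)\leq\dim\alpha+\dim(\tau^\circ\cap D_\gamma)-\dim\tau .
$$
By \eqref{gp}, condition \eqref{g2} holds for $\alpha$ and the embedding $h\circ g$.

Moreover $\alpha\subset\tr M_j$ for some $j$, so $\dim\alpha\leq\dim\alpha_j-1$. Each point of $g(\alpha)$ shares a simplex of $S$ with a point of $M_j$. By (S2) its height is less than $t+2-\dim\alpha_j\leq t+1-\dim\alpha$. This is \eqref{g1} for $h\circ g$.

The set $M$ is still saturated for $h\circ g$. Thus $L'$ is the union of a saturated set and of good simplices of dimension at most $d-1$. After finitely many repetitions no good simplices are left, and the claim follows.

\step{4}{The vertical move}
Let $L^\downarrow\subset J$ be the union of the bottom hyperplane of $J$, the set $P\cap J\cap\{u\leq t\}$, and the vertical segments joining $h(L)\cap J$ to the bottom of $J$. Since $L$ is saturated and satisfies \eqref{L},
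$$
L^\downarrow\cap h(|T|)=h(L)\cap J,\qquad L^\downarrow\cap P=P\cap J\cap\{u\leq t\}.
$$
Choose a locally finite triangulation of $J$ for which $\pi$ is simplicial, $L^\downarrow$ is a full subcomplex, and the intersections of $J$ with $P$, with the walls of $\W_{i-1}$ and with the sets $h(\tau)$, $\tau\in S$, are subcomplexes. Choose $t'\in(t,t+1/2)$ so that no vertex in $P$ has $u$-coordinate in $(t,t']$.

Let $U$ be affine on simplices, with the following values at a vertex $v$:
$$
U(v)=\begin{cases}
u(v)-t' & \text{if } v\in P\cup\partial J,\\
-1+(u(v)-t)/(10n) & \text{otherwise, if } v\in L^\downarrow,\\
\phantom{-}1+(u(v)-t)/(10n) & \text{in the remaining case.}
\end{cases}
$$
Then $U$ increases strictly along every vertical edge. Since $\pi$ is simplicial, each simplex containing a vertical segment has a vertical edge. So $U$ increases strictly along all vertical lines. Replacing the coordinate $u$ by $t'+U$ in $J$ defines a PL homeomorphism $\Theta$, which is the identity on $P$ and outside $J$.

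The values of $U$ at the vertices are bounded away from zero, and they are negative exactly at the vertices of $L^\downarrow$. Consequently $\{U=0\}$ has a bicollar compatible with all subcomplexes, which proves the assertion about cleanness. Also $\{U\leq0\}$ meets each subcomplex in a regular neighbourhood of its intersection with $L^\downarrow$.

\step{5}{Straightening the simplices}
Put $N=\{u\circ\Theta\circ h\leq t'\}$. This set contains $K^-$ and misses $K^+$. If $\tau$ is mixed, then $N\cap\tau$ is a regular neighbourhood in $\tau$ of the collapsible set $L\cap\tau$, and so it is a PL ball.

Define $w=u\circ h-t'$ at the vertices in $|B|$, $w=-1$ at the other lower vertices and $w=1$ at the other upper vertices. Put $N_0=\{w\leq0\}$. Then $N$ and $N_0$ agree on $K^-\cup K^+\cup|B|$, and there we let $G$ be the identity.

Let $\tau$ be a free mixed simplex, and suppose that $G$ is defined on $\partial\tau$ and takes $N_0\cap\partial\tau$ onto $N\cap\partial\tau$. Then the ball $N\cap\tau$ meets $\partial\tau$ in a ball of dimension $\dim\tau-1$. By Newman's theorem \cite[Chapter 3]{RS}, the frontier of $N\cap\tau$ in $\tau$ and the closure of $\tau\setminus N$ are balls. We extend $G$ by coning, first from $\tau\cap\{w=0\}$ to this frontier, and then over the two halves of $\tau$. Induction on $\dim\tau$ defines $G$. Finally we absorb into $G$ the homeomorphisms $g$ of Step~3.
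\end{proof}

\begin{proof}[Proof of Proposition~\ref{Key}]
\step{1}{Construction of the walls}
Given $h_{i-1}$, apply Lemma~\ref{GP}. Then apply Lemma~\ref{wall} to the resulting embedding, once near each point of $a/2+a\zet$. The slabs $J$ are disjoint, so the homeomorphisms obtained can be used simultaneously. This defines $h_i$ and $\W_i$.

Cut the simplices of $S$ along the zero sets of the functions $w$, and subdivide barycentrically to get $T_i$. Each simplex is cut at most once, by a hyperplane which misses its vertices. This gives the bound on the number of simplices and (S1). Vertical moves do not change the other coordinates, which gives (S2). They also preserve $P$ and the earlier walls, so (S3) persists, and it holds for the new walls by Lemma~\ref{wall}. We thus reach $h_n$, $T_n$ and $\W_n$.

\step{2}{Opening the walls}
We define non-decreasing PL functions $\psi_i,\chi_i$ on $\er$ which fix $a\zet$. Let $\{y_i=t\}$ be the wall with $al<t<a(l+1)$. The function $\psi_i$ equals $t$ on $[t-1,t+1]$, and it is affine on $[al,t-1]$ and on $[t+1,a(l+1)]$. The function $\chi_i$ is constant on these last two intervals and affine on $[t-1,t+1]$. Let $\Pi_i$ apply $\psi_i$ to the $i$-th coordinate, and put
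$$
\Pi=\Pi_1\circ\dots\circ\Pi_n,\qquad Z(y)=(\chi_1(y_1),\dots,\chi_n(y_n)).
$$
Taking the preimage under $\Pi_i$ amounts to cutting along each wall $W$ of direction $i$ and inserting $W\times[-1,1]$.

Suppose that these walls are clean for some family, with thin bicollars. The $\Pi_i$-preimage of such a bicollar is again a product of $W$ with an interval, and it meets $\Pi_i^{-1}(E)$ in a product for each $E$ in the family. Stretching the fibres, we get a PL homeomorphism of $\rn$, moving points by at most $C$, which takes each $E$ onto $\Pi_i^{-1}(E)$.

By (S3) we can do this for $i=n$. The homeomorphism obtained preserves $P$ and all walls of $\W_{n-1}$. So these walls are clean for the new sets $\Pi_n^{-1}h_n(\tau)$, and we can continue with $i=n-1,\dots,1$. The result is a PL homeomorphism $\Theta'$ with $|\Theta'-\id|\leq C$, $\Theta'(P)=P$ and
$$
\Theta'(h_n(\tau))=\hat\tau:=\Pi^{-1}(h_n(\tau))\qquad\text{for all }\tau\in T.
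$$
The grid faces in $\partial P$ are unions of sets $h_n(\tau)$ and are equal to their preimages under $\Pi$. Hence $\Theta'$ preserves them.

\step{3}{Parametrization by finitely many models}
For a grid face $q$, let $q^*$ be the closed face of $\W_n$ dual to $q$. The map $(\Pi,Z)$ is a PL homeomorphism of $\rn$ onto $\bigcup_qq^*\times q$, as one checks coordinate by coordinate. By (S1), the map $(h_n^{-1}\circ\Pi,Z)$ identifies $\bigcup_\tau\hat\tau$ with the complex of convex cells
$$
\sigma\times q,\qquad\sigma\in T_n,\quad h_n(\sigma)\subset q^* .
$$
Under this identification $Z$ is the projection onto the second factor. Subdivide this complex barycentrically. Each $\hat\tau$ is then a subcomplex with at most $C$ simplices, and $Z$ is affine and $C$-Lipschitz on each of them. By Step~2, $\hat\tau$ is a PL ball whose boundary is the union of the sets $\hat\tau'$ over the proper faces $\tau'$ of $\tau$.

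Order the vertices of $T$ and those of the new complex. The \emph{type} of $\tau$ is the isomorphism class of the ordered complex $\hat\tau$, with its subcomplexes $\hat\tau'$ labelled by the faces of the ordered simplex $\tau$. There are finitely many possible types, depending only on $n$, and the type of $\tau$ determines the types of its faces.

By induction on the dimension we choose, once for each possible type, a PL homeomorphism of the standard simplex onto that ball which extends the choices for the faces. Together these give a PL homeomorphism $j$ of $|T|$ onto $\bigcup_\tau\hat\tau$ with $j(\tau)=\hat\tau$. Since only finitely many models are used, $Z\circ j$ is $C$-Lipschitz on each simplex of $T$.

\step{4}{Contracting the boxes}
For $0<\epsilon<1$ the map $Z_\epsilon=(1-\epsilon)Z+\epsilon\id$ is a PL homeomorphism of $\rn$ which preserves every grid face. The fixed map $j$ is Lipschitz. So for small $\epsilon$ the map $Z_\epsilon\circ j$ is $(C+1)$-Lipschitz on each simplex. The map $G'=(\Theta'\circ h_n)^{-1}\circ j$ preserves the simplices of $T$, and
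$$
Z_\epsilon\circ j=(Z_\epsilon\circ\Theta'\circ\Theta_n)\circ h\circ(G_n\circ G').
$$
This is the required factorization.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Put $k=[p]$, so that $1\leq k\leq n-3$ and $k<p<k+1$. It is enough to prove \eqref{main} with $1+|Df|^p$ in the integral on the right and with $C\epsilon$ in place of $\epsilon$. The stated inequality follows by applying this to $\lambda f$ with $\lambda$ large.

\step{1}{Cubes on which $f$ is almost affine}
By the theorems of Lusin and Egorov there are an open set $V$ with $K\subset V\Subset\Omega$, a compact set $R\subset K\cap R_f$ and a number $\Lambda\geq1$ with the following properties. The map $f$ is uniformly differentiable at the points of $R$, the restriction $Df|_R$ is continuous, $|Df|$ and $|(Df)^{-1}|$ are at most $\Lambda$ on $R$, and
\begin{equation}\label{tail}
\int_{V\setminus R}(1+|Df|^p)\leq\int_{K\setminus R_f}(1+|Df|^p)+\epsilon .
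\end{equation}
We shall choose a large integer $N$ and small numbers $\eta$, $\kappa$, $r$, in this order, and we put $\delta=\kappa r$. In particular $\delta$ is much smaller than $\eta r/\Lambda$. The symbol $C_1$ denotes constants depending only on $n$, $p$, $\Lambda$ and $N$.

The letter $Q$ will always denote a cube of the grid $r\zet^n$ which meets $R$, and we put $Q_l=(1-l\eta)Q$. Let $A_Q$ be the first-order Taylor polynomial of $f$ at a point of $Q\cap R$. As $r\to0$, the measure of $\bigcup Q\setminus R$ tends to zero, and $|f-A_Q|=o(r)$ on $3Q$ uniformly in $Q$. So for small $r$ we have $3Q\subset V$,
\begin{equation}\label{aff}
|f-A_Q|\leq\delta/100\ \text{ on }3Q,\qquad\text{and}\qquad\sum_Q\int_Q|Df-DA_Q|^p\leq\epsilon .
\end{equation}

Take a homeomorphism $f_0$ with $|f_0-f|\leq r^2$, and apply Theorem~\ref{EK} to $A_Q^{-1}\circ f_0$ on each $Q$, after rescaling. For small $r$ we get a homeomorphism $f_1$ of $\Omega$ with $|f_1-f|\leq\delta/50$ and $f_1=A_Q$ on each $Q_1$.

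\step{2}{The skeleton and the mesh}
Put $E=V\setminus\bigcup Q_1$. By Fubini's theorem there is a translate of the grid $\delta\zet^n$ such that $f$ is of class $W^{1,p}$ on the planes of its $k$-skeleton $X$ in $V$, and
\begin{equation}\label{Fub}
\delta^{n-k}\int_{X\cap E}(1+|Df|^p)\,d\mathcal H^k\leq C\int_E(1+|Df|^p).
\end{equation}
Let $\K$ be the union of the cubes $\sigma$ of this grid which meet $K\cup\bigcup Q$. For small $r$, all the cubes $3\sigma$ lie in $V$.

Let $\rho=\rho_Y$ be given by \eqref{rho} with $Y=X\cup\bigcup Q_1$, and let $\T$ be the triangulation from Lemma~\ref{Whitney}. The oscillation of $f$ on each simplex of $\T$ contained in $Y$ is at most $\delta$. By \eqref{aff} we have $\rho\geq c\delta/\Lambda$ on $\K\cap2Q$.

\step{3}{A topological replacement}
Fix vectors $o_0,\dots,o_n\in\rn$ whose coordinates are algebraically independent over $\mathbb Q$. For a vertex $v\in Q_2$ of $\T$ with colour $l$, let $\Psi(v)$ be a point of $\delta(o_l+N^{-1}\zet^n)$ nearest to $A_Q(v)$. At the other vertices in $Q_1$ put $\Psi(v)=A_Q(v)$. Extend $\Psi$ affinely to the simplices in $Q_1$, and by $A_Q$ to the rest of $Q_1$. Then
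\begin{equation}\label{round}
|\Psi-A_Q|\leq C\delta/N,\qquad|D\Psi-DA_Q|\leq C\Lambda/N .
\end{equation}
For large $N$, the map $\Psi$ is therefore a bi-Lipschitz homeomorphism of $Q_1$ onto $A_Q(Q_1)$ which equals $A_Q$ near $\partial Q_1$.

This rounding has two effects on the simplices $\tau\in\T$ which meet $Q_3$. First, up to scaling by $\delta$ and translations by $2a\delta\zet^n$, the simplices $\Psi(\tau)$ belong to a finite list depending only on $n$, $\Lambda$ and $N$. Second, if $\dim\tau<n$, then $\Psi(\tau)$ contains no segment parallel to a coordinate axis. Indeed, the vertices have different colours, so the relevant minors are non-zero rational polynomials in the coordinates of the $o_l$.

Replace $f_1$ by $\Psi$ on each $Q_1$ and apply Theorem~\ref{KS}. We obtain a PL homeomorphism $H$ of $\Omega$ with
$$
|H-f|\leq\delta/10,\qquad H=\Psi\ \text{ on each }Q_2 .
$$

\step{4}{Control on the skeleton}
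Let $P$ be the union of the closed cubes of the grid $2a\delta\zet^n$ which lie in some $A_Q(Q_4)$, and put $D=H^{-1}(P)$. By \eqref{round} we have $D\subset\bigcup Q_3$.

Cut the simplices of $\T$ which meet $D$ along the $\Psi$-preimages of the hyperplanes of this grid. Then triangulate all cells by coning from their barycentres, in order of increasing dimension. Call the result $\T^*$. In the cubes $Q$, the simplices of $\T^*$ have at most $C_1$ shapes, and those of positive dimension have diameter at least $\delta/C_1$. Outside $\bigcup Q_2$, the triangulation $\T^*$ is the barycentric subdivision of $\T$.

Let $T$ and $B$ be the subcomplexes of $\T^*$ with
$$
|T|=\big((X\cap\K)\setminus D\big)\cup\partial D,\qquad|B|=\partial D .
$$
If we take $2\delta$ as the unit of length in the target, then $h=H|_{|T|}$ satisfies (H1)--(H3). Let $\Theta$ and $G$ be given by Proposition~\ref{Key}. Extend $G$ by coning to a PL homeomorphism of $\Omega$ which preserves the simplices of $\T^*$ and the neighbouring grid cubes, and is the identity elsewhere. Put $F=\Theta\circ H\circ G$. Then $F(D)=P$, and the tangential derivative of $F$ satisfies
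\begin{equation}\label{skel}
|DF|\leq C\delta/\rho\ \text{ on }|T|\setminus\textstyle\bigcup Q_2,\qquad|DF|\leq C_1\ \text{ on }|T|\cap\bigcup Q .
\end{equation}

We now redefine $F$ inside $D$. The map $\Phi=F\circ\Psi^{-1}$ preserves each grid face in $\partial P$ and is $C_1$-Lipschitz on it. Extend $\Phi$ to $P$ as follows. It is the identity on the grid faces disjoint from $\partial P$. On the remaining faces it is defined by coning from their centres, in order of increasing dimension. This gives a PL homeomorphism of $P$ with $|D\Phi|\leq C_1$.

Replace $F$ by $\Phi\circ\Psi$ on $D$. The new $F$ is a PL homeomorphism of $\Omega$. It satisfies \eqref{skel}, $|DF|\leq C_1$ on $D$, and $F=\Psi$ on each $Q_5$.

\step{5}{Filling in and the final estimate}
Let $D_1$ be the union of the cubes of the $\delta$-grid contained in some $Q_5$. Take $\Gamma$ from Lemma~\ref{Conc}, with errors whose sum over the cubes of $\K$ is at most $\epsilon$, and put $g=F\circ\Gamma$.

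All the homeomorphisms composed with $H$ move points by at most $C\delta$, and $G$ and $\Gamma$ are the identity outside $V$. Since $f$ is uniformly continuous on $V$, we have $\|g-f\|_{L^\infty(\Omega)}<\epsilon$ for small $r$.

On $D_1$ we have $g=\Psi$. By \eqref{aff} and \eqref{round}, for large $N$,
$$
\int_{D_1}|Dg-Df|^p\leq C\epsilon+C(\Lambda/N)^p|V|\leq C\epsilon .
$$

Let $\sigma\subset\K$ be a grid cube not contained in $D_1$. If $3\sigma$ misses $\bigcup Q_1$, then $\rho=\rho_X$ on $\sigma$. Lemma~\ref{Conc}, \eqref{skel} and Lemma~\ref{Morrey} bound the energy of $g$ on $\sigma$, up to the error from Lemma~\ref{Conc}, by
$$
C\delta^{n-k}\int_{X\cap3\sigma}(1+|Df|^p)\,d\mathcal H^k .
$$
By \eqref{Fub} the sum of these bounds is at most $C\int_E(1+|Df|^p)$. Every other such $\sigma$ lies in the set $\Sigma=\bigcup(Q\setminus Q_6)$, and there Lemma~\ref{Conc} gives the bound $C_1\delta^n$.

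Both $E$ and $\K\setminus D_1$ are contained in $(V\setminus R)\cup\Sigma$. Therefore
$$
\int_K|Dg-Df|^p\leq C\int_{V\setminus R}(1+|Df|^p)+C\int_\Sigma(C_1+|Df|^p)+C\epsilon .
$$
We have $|\Sigma|\leq6n\eta|V|$, and $C_1$ does not depend on $\eta$, $\kappa$ or $r$. So the second integral is at most $\epsilon$ if $\eta$ was chosen small enough. Together with \eqref{tail} this finishes the proof.
\qed

\subsection{Proof of Corollary~\ref{B}}
We may assume that $0\in\Omega$. The maps $x\mapsto f(\lambda x)$ converge to $f$ in $W^{1,p}(\Omega,\rn)$ and locally uniformly as $\lambda\uparrow1$. Apply Theorem~\ref{A} with $K=\lambda_j\overline\Omega$ and $\epsilon=\epsilon_j$, where $\lambda_j\uparrow1$ and $\epsilon_j\to0$, and put $g_j(x)=g(\lambda_jx)$. These maps are finitely piecewise affine homeomorphisms. They converge to $f$ in $L^p$ and locally uniformly, and
$$
\limsup_{j\to\infty}\int_\Omega|Dg_j-Df|^p\leq C\int_{\Omega\setminus R_f}|Df|^p .
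$$
This gives (i) and (ii). A homeomorphism in $W^{1,s}$ with $s>n-1$ is differentiable almost everywhere \cite[Corollary 2.25]{HK}. So (iii) follows from (ii), applied with a non-integer exponent between $p$ and $n-2$.
\qed

\subsection{Proof of Theorem~\ref{C}}
Normalize $f$ so that $\|Df\|_{L^p}=1$, and extend it to $\er^k$ by reflections. Let $1/\delta$ be a large integer. Use the grid $\delta\zet^k$ in $\er^k$, whose $k$-skeleton is $X=\er^k$. Lemma~\ref{Whitney} with $\rho=\rho_X$ gives a triangulation $T$ of $[0,1]^k$ on whose simplices $f$ oscillates by at most $\delta$. We have $\|\delta/\rho\|_{L^p([0,1]^k)}\leq C$. This follows from Lemma~\ref{Morrey} if $p<\infty$, and directly from \eqref{rho} if $p=\infty$.

By Theorem~\ref{CM} there is a PL embedding $h$ with $|h-f|\leq\delta/10$. Apply Proposition~\ref{Key} with $P=\emptyset$ and with $2\delta$ as the unit of length. The PL embedding $g=\Theta\circ h\circ G$ satisfies $|g-f|\leq C\delta$ and $|Dg|\leq C\delta/\rho$. It remains to let $\delta\to0$.
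\qed

\section{Remark on the range of exponents}\label{Rem}

The condition $p<n-2$ says that the $[p]$-skeleton has codimension at least three. This is used in Step~3 of Lemma~\ref{wall}. There a shadow loses two dimensions and a trail gains one, so the process stops. In codimension two the loss and the gain cancel. We make no claim for $p\geq n-2$, and so Theorem~\ref{A} is not a full solution of the Ball--Evans problem in dimensions $n\geq5$.

Integer exponents are excluded only because Lemma~\ref{Morrey} needs $p>k$, while Lemma~\ref{Conc} needs $p<k+1$. For an integer $p<n-2$, the convergence statements in Corollary~\ref{B}(i) and (ii) remain true if $f\in W^{1,s}$ for some $s>p$. We have not proved them without this extra integrability.

The assumptions $n\geq5$ and $H^3(\Omega;\zet/2)=0$ enter only through Theorem~\ref{KS}. Finally, our approximations are piecewise affine, or $\mathcal C^1$ by \cite{CS}. We do not prove that they can be taken to be diffeomorphisms, and we obtain no estimate for the derivatives of their inverses.

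\end{document}
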